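\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{cite}
\usepackage[margin=1in]{geometry}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\val}{\operatorname{val}}

\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Computing the Width in Three Dimensions in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-0.5in}
\begin{abstract}
The width of a set of $n$ points in $\bbR^3$ is the smallest distance between two parallel planes that enclose the set. The fastest algorithm known for computing it takes $O(n^{3/2+\epsilon})$ expected time [Agarwal and Sharir, Discrete Comput. Geom., 1996]. We give a deterministic algorithm that takes $O(n^{1+\epsilon})$ time, for every fixed $\epsilon>0$. It follows from a more general result: the sum of two piecewise algebraic bivariate functions with $n$ pieces can be minimized in $O(n^{1+\epsilon})$ time, although their overlay may have quadratic size. We obtain the same bound for the minimum-width annulus, the penetration depth of two convex polytopes, the longest segment in a simple polygon, and the vertical distance between two polyhedral terrains.
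\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $P$ be a set of $n$ points in $\bbR^3$. We study the exact computation of the {\em width} of $P$, which is the smallest distance between two parallel planes with $P$ between them. Houle and Toussaint~\cite{HT88} gave an $O(n^2)$ time algorithm. Chazelle, Edelsbrunner, Guibas, and Sharir~\cite{CEGS93} reduced the time to $O(n^{8/5+\epsilon})$; here and below, $\epsilon>0$ is a constant that can be chosen as small as desired. Using randomization, Agarwal, Aronov, and Sharir~\cite{AAS97} obtained $O(n^{17/11+\epsilon})$, and Agarwal and Sharir~\cite{AS96} obtained $O(n^{3/2+\epsilon})$. To the best of our knowledge, the last bound has stood for thirty years, and it has been open whether the exponent can be lowered to $1$, as in the plane.

We show that it can: the width is computable in $O(n^{1+\epsilon})$ deterministic time.

Our algorithm solves a more general problem. Suppose that each of two bivariate functions $F$ and $G$ is given by $n$ semialgebraic pieces of constant complexity with pairwise disjoint domains. We compute $\inf(F+G)$ in $O(n^{1+\epsilon})$ time (Theorem~\ref{theo:sum}). The domains may be curved, and neither convexity, continuity, nor general position is required. The table lists the consequences.

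\begin{center}
\begin{tabular}{lll}
\hline
Problem & Previous bound & This paper\\
\hline
Width in $\bbR^3$ & $O(n^{3/2+\epsilon})$~\cite{AS96} & $O(n^{1+\epsilon})$\\
Minimum-width annulus in $\bbR^2$ & $O(n^{3/2+\epsilon})$~\cite{AS96} & $O(n^{1+\epsilon})$\\
Longest segment in a simple polygon & $O(n^{3/2+\epsilon})$~\cite{AS96} & $O(n^{1+\epsilon})$\\
Penetration depth of convex polytopes in $\bbR^3$ & $O(n^{3/2+\epsilon})$~\cite{AGHRS00} & $O(n^{1+\epsilon})$\\
Vertical distance between polyhedral terrains & $O(n^{4/3+\epsilon})$~\cite{CEGS94} & $O(n^{1+\epsilon})$\\
\hline
\end{tabular}
\end{center}

\paragraph{Related work.}
All five problems ask for the best point in the overlay of two planar maps, and the difficulty lies in the possibly $\Theta(n^2)$ crossings of their edges. The hereditary segment tree of~\cite{CEGS94} groups the crossings into complete bipartite families of near-linear total size. Earlier algorithms treat each family by range searching or by envelope computations in the parameter space of the edges, and the exponent is determined by that space. For the annulus and the longest segment, this approach gave $O(n^{8/5+\epsilon})$ time~\cite{AST94} before the improvements in~\cite{AAS97,AS96}. For terrains, it leads to testing whether one set of lines in $\bbR^3$ lies above another, which Chan and Zheng~\cite{CZ22} do in $O(n^{4/3})$ time. In contrast, we use the disjointness of the pieces of each map at every level of the recursion.

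\paragraph{Our approach.}
We start from the idea behind Wang's recent algorithm for counting intersections of unit circular arcs~\cite{Wa26}. In a hierarchy of planar cells, an arc is {\em short} in the few cells that contain its endpoints. In every other cell that it enters it is {\em long}, and it can be examined through the way it meets the cell boundary. An intersection is counted at the level where the arcs become long, and the rest are passed down. This distinction goes back to work on segments~\cite{CEGS94,Ch93}.

We use the idea twice. The first use is the usual one, and it reduces our problem to the case where the pieces of $F$ are linearly ordered. In the second use, the objects classified as long or short are {\em shadows}: the parts of a piece of $F$ that might improve the best value found so far. A long shadow reaches the boundary of the cell. Along that boundary, the regions that cast the shadows are nested except at a constant number of places. A domination argument then shows that a piece of $G$ needs to look at only a constant number of intervals in the order of $F$, apart from a small fraction of exceptions. The exceptions are absorbed by a search that tolerates a few wrong turns.

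Three other known ideas enter the proof: linearization of polynomial predicates~\cite{YY85,AM94}, small dominating sets in tournaments (see, e.g.,~\cite{ABKKW06}), and searching with lies~\cite{RMKWS80}.

\paragraph{Outline.}
Section~\ref{sec:pre} fixes the model and states the tools. Section~\ref{sec:algo} gives the algorithm for the general problem and for the width. The other four problems are treated in Section~\ref{sec:con}.

\section{Preliminaries}
\label{sec:pre}

Logarithms are to base $2$ unless another base is shown. For $A\subseteq\bbR^2$, we write $\partial A$ for its topological boundary.

\paragraph{Semialgebraic sets.}
The {\em complexity} of a semialgebraic set is the larger of the number and the maximum degree of the polynomials describing it. We say that a quantity is {\em bounded} if it is at most a constant that depends only on the complexity of the input pieces. In particular, a bounded quantity does not depend on $\epsilon$ or on any parameter chosen below. The letter $c$ denotes a sufficiently large bounded constant. The constants in $O(\cdot)$ may depend on $\epsilon$ and on those parameters.

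We use the following standard facts~\cite{BPR06}. A set defined by a fixed first-order formula from a bounded number of sets of bounded complexity has bounded complexity. A set of bounded complexity has a bounded number of connected components, each of bounded complexity. The boundary of a planar semialgebraic set has dimension at most $1$. As is customary for these problems, we use a real RAM that can find the roots of polynomials of constant degree. Thus these operations take $O(1)$ time on $O(1)$ sets.

A planar semialgebraic set is {\em simple} if its projection to the $x$-axis, called its {\em span}, is a point or an open interval, and the set is either the graph of a continuous function over the span or the region strictly between two such graphs, one lying below the other. The functions $\pm\infty$ are allowed as the bounding graphs. By cylindrical decomposition, a planar set of bounded complexity can be partitioned into a bounded number of simple sets of bounded complexity~\cite{BPR06}.

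\begin{observation}\label{obs:order}
Two disjoint simple sets appear in the same order on all vertical lines that meet both.
\end{observation}
\begin{proof}
Each set meets such a line in an interval and contains the graph of a continuous function over its span. These two functions never agree on the intersection of the spans, which is connected.
\end{proof}

\paragraph{Patches and terrains.}
A {\em patch} $s\subseteq\bbR^3$ is the graph of a function $f_s:D(s)\to\bbR$, where $D(s)\subseteq \bbR^2$ is called its {\em domain}, such that $s$ is semialgebraic of bounded complexity. A {\em terrain} is a finite set of patches with pairwise disjoint domains. For patches $r,b$ and a set $w\subseteq\bbR^2$, define
\[
\val_w(r,b)=\inf\{f_r(p)+f_b(p): p\in D(r)\cap D(b)\cap w\},\qquad \val(r,b)=\val_{\bbR^2}(r,b),
\]
where $\inf\emptyset=+\infty$. In the {\em two-terrain problem}, we are given a red terrain and a blue terrain, and we seek a red patch $r$ and a blue patch $b$ that minimize $\val(r,b)$.

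\paragraph{Cuttings and nets.}
We need two known results, both with constant parameters only. A simplex may be unbounded.

\begin{theorem}[Cuttings~\cite{Ch93,Ma95}]\label{theo:cutting}
Given a multiset of $n$ hyperplanes in $\bbR^L$ and a constant $\rho\geq 1$, one can compute deterministically in $O(n)$ time at most $c_L\rho^L$ closed full-dimensional simplices that cover $\bbR^L$, such that the interior of each is met by at most $n/\rho$ of the hyperplanes. The constant $c_L$ depends only on $L$.
\end{theorem}

The second result is the deterministic construction of nets, applied to a semialgebraic range space.

\begin{theorem}[Nets~\cite{Ma95,AM94}]\label{theo:net}
Fix a complexity bound. Given a family $X$ of $m$ planar sets within this bound and a constant $t\geq 2$, one can compute deterministically in $O(m)$ time a subfamily $N$ of size at most $c'\,t\log t$ with the following property. Every planar set within the complexity bound that misses all members of $N$ meets at most $m/t$ members of $X$. The constant $c'$ depends only on the complexity bound.
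\end{theorem}

\section{The algorithm}
\label{sec:algo}

We first reduce the width problem to the two-terrain problem. The remainder of the section solves the latter.

\begin{lemma}\label{lem:width}
Computing the width of $P$, together with an optimal pair of planes, reduces in $O(n\log n)$ time to three two-terrain problems with $O(n)$ patches each.
\end{lemma}
\begin{proof}
Let $h_P(u)=\max_{q\in P}\langle q,u\rangle$. The width is the minimum of $(h_P(u)+h_P(-u))/\|u\|$ over $u\neq 0$. After scaling $u$, one of its coordinates is $1$ and the other two lie in $[-1,1]$. The three cases are alike, so let $u=(x,y,1)$ with $(x,y)\in[-1,1]^2$.

The function $h_P(x,y,1)$ is the upper envelope of $n$ affine functions. Its maximization diagram has size $O(n)$ and is computable in $O(n\log n)$ time by intersecting halfspaces in $\bbR^3$. Clip the diagram to the square and triangulate it. Over each vertex, open edge, and open triangle, the function $F=h_P(u)/\|u\|$ defines a patch. These patches form the red terrain. The blue terrain is obtained in the same way from $G=h_P(-u)/\|u\|$.

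Given an optimal pair $(r,b)$, take a lowest point in the closure of the graph of $f_r+f_b$ over $D(r)\cap D(b)$. Since $F+G$ is continuous on the compact square, this point exists and gives an optimal direction. The two planes are then found in $O(n)$ time.
\end{proof}

\subsection{Minimizing the sum of two terrains: Algorithm overview}
\label{sec:overview}

Now let $n$ be the total number of patches. After splitting each patch into $O(1)$ parts, we may assume that all domains are simple.

A {\em slab} is a set $I\times\bbR$, where $I$ is an interval or a point. A patch is {\em long} in the slab if the span of its domain contains $I$. It is {\em short} if the span meets $I$ without containing it. A {\em stack} is a set of patches of one terrain that are long in a common slab and have been clipped to that slab. By Observation~\ref{obs:order}, the domains of a stack are linearly ordered in the $y$-direction. Every subset of a stack is again a stack.

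The {\em stack problem} is the case of the two-terrain problem in which one terrain is a stack and the other has simple domains.

\begin{lemma}\label{lem:slabs}
The two-terrain problem reduces in $O(n\log^2 n)$ time to stack problems of total size $O(n\log n)$, each of size $O(n)$, with the stacks sorted.
\end{lemma}
\begin{proof}
The endpoints of the spans partition the $x$-axis into $O(n)$ points and open intervals. Build a balanced binary tree with these as leaves, so that each node represents a slab. The {\em list} of the root contains all patches. The list of any other node contains the patches that are short in its parent and whose domains meet its own slab. A patch is short in at most two nodes per level, so it belongs to $O(\log n)$ lists.

Each list yields two stack problems. One pairs its long red patches, clipped to the slab, with all of its blue patches. The other has the colors exchanged.

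Consider a red patch $r$, a blue patch $b$, and a point $p\in D(r)\cap D(b)$. Both patches are long in the leaf containing $p$. On the path from the root to that leaf, take the first node in which at least one of them is long. Both are in the list of this node, so one of its two stack problems has optimum at most $f_r(p)+f_b(p)$. Conversely, clipping cannot decrease the value of a pair. Hence the best answer to the stack problems solves the original problem.
\end{proof}

From now on we consider one stack problem. By symmetry, the stack $R$ is red and the other terrain $B$ is blue. We keep the smallest value $\theta$ found so far, together with its pair; initially $\theta=+\infty$. To {\em test} a pair $(r,b)$ is to replace $\theta$ by $\min\{\theta,\val(r,b)\}$, which takes $O(1)$ time. This is the only way in which $\theta$ changes. If $\theta$ becomes $-\infty$, we stop.

We will partition the plane into a large constant number of sets of bounded complexity, called {\em windows}, each of which meets few blue domains. A red domain may meet all the windows, so we cannot afford to pass it to every window that it meets. Section~\ref{sec:search} shows how to dispose of half of the pairs (red patch, window) without recursion, provided that each patch has at least $K$ windows. The constant $K$ does not depend on the total number of windows. Section~\ref{sec:recursion} repeats this step until each red patch has fewer than $K$ windows left, and then recurses.

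\subsection{Searching a stack}
\label{sec:search}

The next lemma contains the geometric part of the argument. Its point is that $k$ does not depend on $a$.

\begin{lemma}\label{lem:guide}
There is a bounded integer $k\geq 1$ such that, for every integer $a\geq 2$ and every $\eta>0$, there is an integer $K=K(a,\eta)$ with the following property. Let $H$ be a red stack, divided into at most $a$ groups of consecutive patches. Let $W$ be a set of pairwise disjoint windows with $K\leq |W|=O(1)$. In $O(|H|)$ time we can compute sets $E_w\subseteq H$, for $w\in W$, and a data structure, called a {\em guide}, such that:
\begin{enumerate}
\item $\sum_{w\in W}|E_w|\leq \eta\,|H|\,|W|$.
\item Given a blue patch $b$ and a window $w\in W$, the guide takes $O(1)$ time to test some pairs and then name at most $k$ groups. These groups contain every $r\in H\setminus E_w$ with $\val_w(r,b)<\theta$, where $\theta$ is the value after the tests.
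\end{enumerate}
\end{lemma}

We postpone the proof to Section~\ref{sec:guideproof} and first show how guides are used. Given $\epsilon\in(0,1)$, fix
\[
a=\lceil (4k)^{1/\epsilon}\rceil,\qquad \eta=\frac{1}{2\log a},\qquad K=K(a,\eta).
\]

\begin{lemma}\label{lem:settle}
Let $H$ be a red stack of $h$ patches, and let $W$ be a set of pairwise disjoint windows with $K\leq |W|=O(1)$. In $O(h\log(2h))$ time we can mark at least half of the pairs in $H\times W$ as {\em settled} and build a structure for the following search. Given a blue patch $b$ and $w\in W$, the search takes $O(h^{\epsilon})$ time and ensures that $\theta\leq\val_w(r,b)$ for every $r$ such that $(r,w)$ is settled.
\end{lemma}
\begin{proof}
Let $d=\lceil\log_a h\rceil$. Build a tree whose root holds $H$ and in which a node $\nu$ at depth $i$ holds a set $H_\nu$ of at most $a^{d-i}$ consecutive patches. If $i<d$, then $H_\nu$ is divided into at most $a$ groups, which are held by the children of $\nu$. Apply Lemma~\ref{lem:guide} at each internal node $\nu$, always with the same $W$, and let $E_{\nu,w}$ be the resulting sets. This takes $O(h)$ time per level.

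Let $e(r,w)$ be the number of nodes $\nu$ with $r\in E_{\nu,w}$. The nodes of each level partition $H$, so
\[
\sum_{r\in H}\sum_{w\in W}e(r,w)\leq \eta d\cdot h|W|.
\]
We mark $(r,w)$ as settled if $e(r,w)\leq 2\eta d$. By Markov's inequality, at least half of the pairs are settled.

The search for $(b,w)$ is a depth-first traversal from the root. At an internal node, we consult its guide. A step to a child named by the guide is {\em free}, and a step to any other child is {\em paid}. We visit every node that can be reached from the root with at most $2\eta d$ paid steps. At a leaf holding $r$, we test $(r,b)$.

Suppose that $(r,w)$ is settled and that $\val_w(r,b)<\theta$ after the search. As $\theta$ never increases, this inequality held throughout. By Lemma~\ref{lem:guide}(2), the step from a visited node $\nu$ toward the leaf of $r$ is paid only if $r\in E_{\nu,w}$. There are at most $2\eta d$ such nodes. Hence the search reached that leaf and made $\theta\leq\val(r,b)\leq\val_w(r,b)$, a contradiction.

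For the running time, consider the visited nodes at depth $i$. There are $2^i$ ways to choose which steps are paid. A free step has at most $k$ choices, and a paid step has at most $a$. Thus there are at most $(2k)^i a^{2\eta d}=(2k)^i2^d$ such nodes. The sum over $i\leq d$ is at most $2(4k)^d\leq 2a^{\epsilon d}\leq 2(ah)^{\epsilon}$, and each node costs $O(1)$ time.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:guide}}
\label{sec:guideproof}

Let $h=|H|$. For $U\subseteq\bbR^3$ and $p\in\bbR^2$, write $U(p)=\{z:(p,z)\in U\}$. We call $U$ {\em downward closed} if $z\in U(p)$ and $z'<z$ imply $z'\in U(p)$. For a blue patch $b$ and $\theta\in\bbR\cup\{+\infty\}$, define the {\em probe}
\[
Q(b,\theta)=\{(p,z): p\in D(b),\ z+f_b(p)<\theta\}.
\]
It is downward closed and has bounded complexity. A red patch $r$ meets it if and only if $\val(r,b)<\theta$. Likewise, $r$ meets it at a point over $w$ if and only if $\val_w(r,b)<\theta$.

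Our first step replaces all possible probes by a constant number of regions.

\begin{lemma}\label{lem:classes}
For every constant $\delta\in(0,1)$, we can compute in $O(h)$ time at most $M=c\,\delta^{-c}$ {\em classes} of downward closed sets, such that every probe belongs to a class and such a class can be found in $O(1)$ time. Each class $\Delta$ is of one of two kinds:
\begin{enumerate}
\item It is {\em blocked}, and we know a patch of $H$ that meets every member of $\Delta$.
\item It is {\em shallow}, and the union $U_\Delta$ of its members meets at most $\delta h$ patches of $H$.
\end{enumerate}
Each $U_\Delta$ is downward closed and has bounded complexity, independently of $\delta$.
\end{lemma}
\begin{proof}
Fix a complexity bound that is valid for all patches and probes. A subset of $\bbR^3$ within this bound can be encoded by a real vector $y$ of bounded length, which lists the coefficients of its polynomials and indicates which sign vectors belong to the set. Let $S_y$ be the set encoded by $y$, and let $Q_y$ be its downward closure. A probe with code $y$ equals $Q_y$.

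By quantifier elimination, whether $S_x$ meets $Q_y$ is determined by the signs of fixed polynomials $\pi_1(x,y),\ldots,\pi_s(x,y)$. Let $v(y)\in\bbR^L$ list the monomials in $y$ that occur in them. Both $s$ and $L$ are bounded. For a fixed $x$, each $\pi_i(x,y)$ is an affine function of $v(y)$. Thus each patch of $H$ gives $s$ affine functions on $\bbR^L$. Apply Theorem~\ref{theo:cutting}, with $\rho=s/\delta$, to the zero sets of the nonconstant ones.

Each relatively open face $\phi$ of each simplex, including its interior, gives a class $\Delta=\{Q_y: v(y)\in\phi\}$. Empty classes are discarded. There are at most $c\,\delta^{-c}$ classes, and we locate a probe by trying them all. Since $\phi$ is described by a bounded number of linear conditions, $U_\Delta$ has bounded complexity. It is a union of downward closed sets, so it is downward closed.

For each class and each patch, we decide in $O(1)$ time whether the patch meets all members of the class. Suppose that no patch does so for $\Delta$, and let $r$ be a patch that meets $U_\Delta$. Then $r$ meets some but not all members of $\Delta$, so one of its affine functions does not have constant sign on $\phi$. Since $\phi$ is relatively open and convex, this function takes both positive and negative values on $\phi$. Its zero set therefore meets the interior of the simplex. This happens for at most $sh/\rho=\delta h$ patches.
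\end{proof}

We apply Lemma~\ref{lem:classes} with a value of $\delta$ to be chosen later. In the construction of the sets $E_w$, only shallow classes are considered.

\paragraph{Long and short shadows.}
The {\em shadow} of a class $\Delta$ on a patch $r\in H$ is the planar set
\[
Z(r,\Delta)=\{p\in D(r): f_r(p)\in U_\Delta(p)\}.
\]
It has bounded complexity, and hence at most $c$ connected components. A component that meets a window $w$ is {\em short} in $w$ if it is contained in $w$, and {\em long} in $w$ otherwise. Let $E'_w$ be the set of patches $r\in H$ such that some shadow on $r$ has a component that is short in $w$.

\begin{observation}\label{obs:long}
We have $\sum_{w\in W}|E'_w|\leq cMh$. If $r\notin E'_w$ and $Z(r,\Delta)$ meets $w$, then $Z(r,\Delta)$ meets $\partial w$.
\end{observation}
\begin{proof}
The shadows on a patch have at most $cM$ components in total. The windows are disjoint, so each component is contained in at most one of them. For the second statement, a connected set that meets both $w$ and its complement meets $\partial w$.
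\end{proof}

\paragraph{Comparing the classes on the boundary of a window.}
We associate a planar {\em band} with each group of $H$. On each vertical line in the slab of the stack, the band consists of the first and last domains of the group and everything between them. A band has bounded complexity and contains all the domains of its group. Since the groups consist of consecutive patches, the bands are pairwise disjoint.

Fix $w\in W$. Partition $\partial w$ into a bounded number of simple sets of bounded complexity, which we call {\em sides}. Each side is a point or is homeomorphic to an open interval. A {\em gate} is a connected component of the intersection of a side with a band. The gates are pairwise disjoint, and there are at most $ca$ of them. For a gate $I$ and a class $\Delta$, let
\[
C(\Delta,I)=\{r\in H: Z(r,\Delta)\cap I\neq\emptyset\}.
\]
All patches of $C(\Delta,I)$ belong to the group whose band contains $I$.

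\begin{observation}\label{obs:nested}
There is a bounded integer $k\geq 1$ with the following property. For any two classes $\Delta,\Delta'$, all but at most $k$ gates $I$ satisfy $C(\Delta,I)\subseteq C(\Delta',I)$ or $C(\Delta',I)\subseteq C(\Delta,I)$.
\end{observation}
\begin{proof}
The set $X=\{p\in\bbR^2: U_\Delta(p)\subseteq U_{\Delta'}(p)\}$ has bounded complexity. It therefore meets each side in a bounded number of points and subarcs. Let $k$ bound the total number of these points and of the endpoints of these subarcs, over all sides. The value of $k$ depends only on the complexities of $w$, $U_\Delta$, and $U_{\Delta'}$, and not on $a$, $\delta$, or $|W|$.

At most $k$ gates contain one of these points. Any other gate $I$ is a connected part of a side, so it lies in $X$ or is disjoint from $X$. In the first case, $U_\Delta(p)\subseteq U_{\Delta'}(p)$ for all $p\in I$, which gives $C(\Delta,I)\subseteq C(\Delta',I)$. In the second case, $U_{\Delta'}(p)\subseteq U_{\Delta}(p)$ for all $p\in I$, because any two downward closed subsets of $\bbR$ are nested. This gives the opposite inclusion.
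\end{proof}

\begin{lemma}\label{lem:dominate}
In $O(h)$ time we can find a set $E''_w\subseteq H$ of size at most $(ca)^{k+1}(1+\log M)\,\delta h$ such that, for every class $\Delta$, at most $k$ gates $I$ satisfy $C(\Delta,I)\not\subseteq E''_w$.
\end{lemma}
\begin{proof}
Consider a set $J$ of $k+1$ gates. Say that $\Delta'$ {\em dominates} $\Delta$ on $J$ if $C(\Delta,I)\subseteq C(\Delta',I)$ for at least one $I\in J$. Every class dominates itself. By Observation~\ref{obs:nested}, one of any two classes dominates the other. By averaging, among any $m\geq 1$ classes there is one that dominates at least $(m+1)/2$ of them. Select such a class, remove the classes that it dominates, and repeat. This selects at most $1+\log M$ classes, and every class is dominated on $J$ by one of them.

Do this for each of the at most $(ca)^{k+1}$ sets $J$. Let $E''_w$ consist of the patches that meet $U_{\Delta'}$ for some selected class $\Delta'$. Each selected class is shallow and contributes at most $\delta h$ patches, which gives the size bound. The numbers of classes and gates are constant, so the computation takes $O(h)$ time.

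Suppose that some class $\Delta$ has $k+1$ gates $I$ with $C(\Delta,I)\not\subseteq E''_w$, and let $J$ consist of these gates. A selected class $\Delta'$ dominates $\Delta$ on $J$. Hence $C(\Delta,I)\subseteq C(\Delta',I)\subseteq E''_w$ for some $I\in J$, a contradiction.
\end{proof}

\paragraph{The exceptional sets.}
Let $E_w=E'_w\cup E''_w$. Since $M=c\,\delta^{-c}$, the product $(1+\log M)\delta$ tends to $0$ with $\delta$. We can therefore choose $\delta$, depending only on $a$ and $\eta$, so that
\[
(ca)^{k+1}(1+\log M)\,\delta\leq\eta/2.
\]
We then set $K=\lceil 2cM/\eta\rceil$. For $|W|\geq K$, Observation~\ref{obs:long} and Lemma~\ref{lem:dominate} give
\[
\sum_{w\in W}|E_w|\leq cMh+\frac{\eta}{2}\,h|W|\leq \eta h|W|.
\]
This is part (1) of Lemma~\ref{lem:guide}.

\paragraph{The guide.}
The guide stores the classes and, for each blocked class, its blocking patch. For each shallow class $\Delta$ and each $w\in W$, it also stores the set $A(\Delta,w)$ of groups whose bands contain a gate $I$ of $w$ with $C(\Delta,I)\not\subseteq E''_w$. By Lemma~\ref{lem:dominate}, $|A(\Delta,w)|\leq k$.

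Given $(b,w)$, the guide finds a class containing $Q(b,\theta)$. If the class is blocked by a patch $r$, the guide tests $(r,b)$ and starts again with the new $\theta$. From then on $\theta\leq\val(r,b)$, so the probe misses $r$ and cannot belong to that class again. After at most $M$ tests, the probe is therefore located in a shallow class $\Delta$. The guide then names the groups in $A(\Delta,w)$.

Let $r\in H\setminus E_w$ satisfy $\val_w(r,b)<\theta$. Then $r$ meets $Q(b,\theta)\subseteq U_\Delta$ at a point over $w$, so $Z(r,\Delta)$ meets $w$. By Observation~\ref{obs:long}, $Z(r,\Delta)$ contains a point of $\partial w$. This point is in $D(r)$, so it lies in a gate $I$ within the band of the group of $r$. Thus $r\in C(\Delta,I)\setminus E''_w$, and the group of $r$ is in $A(\Delta,w)$. This is part (2), and the proof of Lemma~\ref{lem:guide} is complete.

\subsection{Solving the stack problem}
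\label{sec:recursion}

The windows come from the usual vertical decomposition of a net. We include the argument to show that degenerate inputs cause no difficulty.

\begin{lemma}\label{lem:windows}
Let $B$ be a terrain of $m$ patches with simple domains, and let $t$ be a constant with $2\leq t<m$. In $O(m)$ time we can partition the plane into at most $c\,t\log t$ windows, each of which meets at most $m/t$ domains of $B$. The windows have bounded complexity, independently of $t$.
\end{lemma}
\begin{proof}
Let $N$ be the subfamily of domains given by Theorem~\ref{theo:net}, for a complexity bound large enough to include the sets defined next. On each vertical line, list the members of $N$ that meet the line in their vertical order, with two sentinels at $\pm\infty$. For each pair of entries and each maximal interval of $x$-coordinates over which they are consecutive, form a window from the points that lie strictly between the two entries over this interval. Such a window is determined by two domains and an interval, so it has bounded complexity. It misses $N$, so it meets at most $m/t$ domains. Each member of $N$ is also made a window, and it meets only one domain. After empty windows are discarded, the windows partition the plane.

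As a vertical line sweeps the plane, each member of $N$ is inserted into the list once and deleted at most once. By Observation~\ref{obs:order}, the list does not change otherwise. Simultaneous changes can be performed one at a time. An insertion creates two consecutive pairs and a deletion creates one. Hence there are at most $4|N|+1$ windows in all.
\end{proof}

\begin{lemma}\label{lem:stack}
A stack problem with $n$ patches can be solved in $O(n^{1+2\epsilon}\log^2 n)$ time.
\end{lemma}
\begin{proof}
The constant $K$ was fixed in Section~\ref{sec:search}, and it does not depend on the number of windows. Choose a constant $t\geq 2$ so large that $K\leq t^{\epsilon}$ and $c\log t\leq t^{\epsilon}$.

We describe a recursive procedure whose input is a stack $R$ and a terrain $B$. It ensures that $\theta\leq\val(r,b)$ for all $(r,b)\in R\times B$. If $|B|\leq t$, it tests all pairs. Otherwise, it computes the windows of Lemma~\ref{lem:windows}. Each $r\in R$ keeps a set $V(r)$ of {\em pending} windows, which initially contains all of them. We call $r$ {\em active} if $|V(r)|\geq K$. While there is an active patch, we perform the following round.
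\begin{enumerate}
\item Partition the active patches according to their sets $V(r)$. This gives $O(1)$ stacks.
\item For each such stack $H$, with common pending set $W$, apply Lemma~\ref{lem:settle}. Run the search for every $(b,w)\in B\times W$.
\item For each settled pair $(r,w)$, remove $w$ from $V(r)$.
\end{enumerate}
When no active patch remains, define for each window $w$
\[
R_w=\{r\in R: w\in V(r)\},\qquad B_w=\{b\in B: D(b)\cap w\neq\emptyset\}.
\]
We recurse on $(R_w,B_w)$ if both sets are nonempty. The patches are not clipped to $w$, so their complexity does not grow.

For correctness, consider a pair $(r,b)$ with $\val(r,b)<+\infty$. The windows form a finite partition of the plane, so $\val(r,b)=\val_w(r,b)$ for some window $w$, and then $b\in B_w$. If $w$ was removed from $V(r)$, the search for $(b,w)$ in that round made $\theta\leq\val_w(r,b)$. Otherwise $r\in R_w$, and the recursive call makes $\theta\leq\val(r,b)$.

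We now bound the time. Each round at least halves the sum of $|V(r)|$ over the active patches, so there are $O(\log n)$ rounds. By Lemma~\ref{lem:settle}, a round takes $O(|R|\log n+|B|n^{\epsilon})$ time. Apart from its recursive calls, the procedure therefore takes $O((|R|+|B|)n^{\epsilon}\log n)$ time. The subproblems satisfy
\[
\sum_w|R_w|\leq K|R|\leq t^{\epsilon}|R|,\qquad
\sum_w|B_w|\leq (c\log t)|B|\leq t^{\epsilon}|B|,\qquad |B_w|\leq |B|/t.
\]
By the last inequality, level $i$ of the recursion exists only if $t^i\leq n$. By the first two, the total size of its subproblems is at most $t^{\epsilon i}n\leq n^{1+\epsilon}$. Summing over the $O(\log n)$ levels proves the lemma.
\end{proof}

\subsection{Putting it all together}

The constants were chosen in the order $k,a,\eta,\delta,K,t$. The first depends only on the complexity of the input patches, and each of the others depends only on that complexity, $\epsilon$, and the preceding ones. By Lemmas~\ref{lem:slabs} and~\ref{lem:stack}, the two-terrain problem takes $O(n^{1+2\epsilon}\log^3 n)$ time. Replacing $\epsilon$ by $\epsilon/3$ gives the general result.

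\begin{theorem}\label{theo:sum}
Let $F$ and $G$ be partial functions on $\bbR^2$, each given by at most $n$ semialgebraic patches of constant complexity with pairwise disjoint domains. For every fixed $\epsilon>0$, the infimum of $F+G$ over their common domain, and a pair of patches with this value, can be computed deterministically in $O(n^{1+\epsilon})$ time.
\end{theorem}

Lemma~\ref{lem:width} now yields our result on the width.

\begin{theorem}\label{theo:width}
For every fixed $\epsilon>0$, the width of $n$ points in $\bbR^3$, and a pair of planes attaining it, can be computed deterministically in $O(n^{1+\epsilon})$ time.
\end{theorem}

\section{Concluding remarks}
\label{sec:con}

Theorem~\ref{theo:width} shows that the exponent of the three-dimensional width problem is $1$. The hidden constants grow very quickly as $\epsilon$ decreases, so the algorithm is not practical. We do not know whether $O(n\log^{O(1)}n)$ time is possible. Our proof needs the domains to be disjoint within each color: the red ones to form the bands, and the blue ones to keep the number of windows small. It therefore does not apply to arbitrary red and blue lines in $\bbR^3$.

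We finish by deriving the other bounds in the table of Section~\ref{sec:intro}. Each algorithm is deterministic and takes $O(n^{1+\epsilon})$ time.

\paragraph{The minimum-width annulus.}
Let $P$ be a set of $n$ points in the plane. The thinnest annulus with center $p$ that contains $P$ has width $F(p)+G(p)$, where $F(p)=\max_{q\in P}\|p-q\|$ and $G(p)=-\min_{q\in P}\|p-q\|$. The farthest-point and nearest-point Voronoi diagrams can be computed and decomposed into $O(n)$ relatively open trapezoids, edges, and vertices in $O(n\log n)$ time. They represent $F$ and $G$ as terrains, so Theorem~\ref{theo:sum} gives $\theta=\inf(F+G)$ and a pair $(r,b)$ with this value.

If the closure of the graph of $f_r+f_b$ has a point at height $\theta$, then by continuity this point gives an optimal center. Otherwise, a minimizing sequence tends to infinity. As $p$ tends to infinity with limiting direction $u$, the value $F(p)+G(p)$ tends to the width of $P$ in direction $u$. In this case, $\theta$ is the planar width of $P$, and the optimal annulus degenerates to a narrowest strip.

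\paragraph{Penetration depth.}
Let $P$ and $P'$ be convex polytopes in $\bbR^3$ with $n$ vertices in total and with intersecting interiors. Their penetration depth is the length of a shortest translation of $P'$ that makes the interiors disjoint. This is the distance from the origin to the boundary of the Minkowski sum $P+(-P')$, which equals $\min_{u\neq0}(h_P(u)+h_{P'}(-u))/\|u\|$. The construction of Lemma~\ref{lem:width}, applied to each of the six faces of the cube $[-1,1]^3$, reduces this minimization to Theorem~\ref{theo:sum}.

\paragraph{The longest segment in a simple polygon.}
We compute the supremum of the lengths of the segments in the interior of a simple $n$-gon. If no three vertices are collinear, this is also the length of a longest segment in the closed polygon. Indeed, the line of such a segment contains at most two vertices, so the segment can be shortened slightly and moved off the boundary.

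Cut the polygon along a diagonal $e$ into two parts with at most $2n/3+O(1)$ vertices each~\cite{Ch82}, and recurse on both. Segments in the interior can be perturbed, so it remains to consider those that cross the relative interior of $e$ and whose lines contain no vertex. Place $e$ on the $y$-axis, and represent a line crossing $e$ by its slope and intercept. Chazelle and Guibas~\cite{CG89} show that, for each part, grouping these lines by the first edge hit after entering through $e$ gives a convex subdivision of size $O(n)$, computable in $O(n\log n)$ time. On each open face, the distance along the line from $e$ to that edge is a semialgebraic function of constant complexity. Decomposing the faces gives two terrains $F$ and $G$, one for each part. The desired length is $\sup(F+G)$, which Theorem~\ref{theo:sum} computes from $-F$ and $-G$. The recursion takes $O(n^{1+\epsilon})$ time in total.

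\paragraph{The distance between two terrains.}
Let two polyhedral terrains of total size $n$ be the graphs of continuous functions $F$ and $G$ over a common polygon. Triangulate their faces, and use Theorem~\ref{theo:sum} to compute $\min(F-G)$ and $\min(G-F)$. If one of these numbers is positive, it is the smallest vertical distance between the terrains. Otherwise, the terrains intersect. The same argument applies to terrains made of curved semialgebraic patches of constant complexity.

\begin{thebibliography}{99}

\bibitem{AAS97} P.~K. Agarwal, B.~Aronov, and M.~Sharir. Computing envelopes in four dimensions with applications. {\em SIAM Journal on Computing}, 26:1714--1732, 1997.

\bibitem{AGHRS00} P.~K. Agarwal, L.~J. Guibas, S.~Har-Peled, A.~Rabinovitch, and M.~Sharir. Penetration depth of two convex polytopes in 3D. {\em Nordic Journal of Computing}, 7:227--240, 2000.

\bibitem{AM94} P.~K. Agarwal and J.~Matou\v{s}ek. On range searching with semialgebraic sets. {\em Discrete and Computational Geometry}, 11:393--418, 1994.

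\bibitem{AS96} P.~K. Agarwal and M.~Sharir. Efficient randomized algorithms for some geometric optimization problems. {\em Discrete and Computational Geometry}, 16:317--337, 1996.

\bibitem{AST94} P.~K. Agarwal, M.~Sharir, and S.~Toledo. Applications of parametric searching in geometric optimization. {\em Journal of Algorithms}, 17:292--318, 1994.

\bibitem{ABKKW06} N.~Alon, G.~Brightwell, H.~A. Kierstead, A.~V. Kostochka, and P.~Winkler. Dominating sets in $k$-majority tournaments. {\em Journal of Combinatorial Theory, Series B}, 96:374--387, 2006.

\bibitem{BPR06} S.~Basu, R.~Pollack, and M.-F. Roy. {\em Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.

\bibitem{CZ22} T.~M. Chan and D.~W. Zheng. Hopcroft's problem, log-star shaving, 2D fractional cascading, and decision trees. In {\em Proceedings of the 33rd ACM-SIAM Symposium on Discrete Algorithms (SODA)}, pages 190--210, 2022.

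\bibitem{Ch82} B.~Chazelle. A theorem on polygon cutting with applications. In {\em Proceedings of the 23rd IEEE Symposium on Foundations of Computer Science (FOCS)}, pages 339--349, 1982.

\bibitem{Ch93} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. {\em Discrete and Computational Geometry}, 9:145--158, 1993.

\bibitem{CEGS93} B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir. Diameter, width, closest line pair, and parametric searching. {\em Discrete and Computational Geometry}, 10:183--196, 1993.

\bibitem{CEGS94} B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir. Algorithms for bichromatic line-segment problems and polyhedral terrains. {\em Algorithmica}, 11:116--132, 1994.

\bibitem{CG89} B.~Chazelle and L.~J. Guibas. Visibility and intersection problems in plane geometry. {\em Discrete and Computational Geometry}, 4:551--581, 1989.

\bibitem{HT88} M.~E. Houle and G.~T. Toussaint. Computing the width of a set. {\em IEEE Transactions on Pattern Analysis and Machine Intelligence}, 10:761--765, 1988.

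\bibitem{Ma95} J.~Matou\v{s}ek. Approximations and optimal geometric divide-and-conquer. {\em Journal of Computer and System Sciences}, 50:203--208, 1995.

\bibitem{RMKWS80} R.~L. Rivest, A.~R. Meyer, D.~J. Kleitman, K.~Winklmann, and J.~Spencer. Coping with errors in binary search procedures. {\em Journal of Computer and System Sciences}, 20:396--404, 1980.

\bibitem{Wa26} H.~Wang. Counting unit circular arc intersections. In {\em Proceedings of the 43rd International Symposium on Theoretical Aspects of Computer Science (STACS)}, 2026. arXiv:2602.01074.

\bibitem{YY85} A.~C. Yao and F.~F. Yao. A general approach to $d$-dimensional geometric queries. In {\em Proceedings of the 17th ACM Symposium on Theory of Computing (STOC)}, pages 163--168, 1985.

\end{thebibliography}

\end{document}
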